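\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GR}{\Gamma_{\mathbb R}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cov}{\operatorname{covol}}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\B}{\mathcal B}

\begin{document}

\title[A second moment on $GL(n)$]{An asymptotic formula for a short second moment of Rankin--Selberg $L$-functions on $GL(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a tempered Hecke--Maa{\ss} cusp form for $SL_n(\Z)$, $n\ge3$. We evaluate asymptotically the harmonically weighted second moment of $L(f\times\bar g,1/2+it)$ over the cusp forms $g$ in a unit spectral window around $f$. This replaces an upper bound of Blomer. The formula holds for each fixed $t$ (non-zero if $n$ is even) whenever the predicted mean value tends to infinity, and for all $f$ after integration over an arbitrarily short fixed interval of such $t$.
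\end{abstract}

\maketitle

\section{Introduction}

When two cusp forms have almost the same spectral parameters, the conductor of their Rankin--Selberg $L$-function drops, and the second moment over a window of bounded size is exactly as strong as the convexity bound. Blomer \cite{Bl} estimated this moment in all ranks by means of a period integral. In this paper we determine its asymptotic behaviour.

Let $f$ be a Hecke--Maa{\ss} cusp form for $SL_n(\Z)$, tempered at infinity. Let $\alpha\in(i\R)^n$ be its Langlands parameter, ordered by decreasing imaginary part, and put $\nu_j=(\alpha_j-\alpha_{j+1})/n$. For a second form $g$ we write $\beta$ and $\mu$. Put $\GR(s)=\pi^{-s/2}\Gamma(s/2)$ and
\[
D=\prod_{j<k}(1+|\alpha_j-\alpha_k|),\qquad
d_{\rm spec}\mu=\prod_{j<k}\Bigl|\frac{\GR(1+\beta_j-\beta_k)}{\GR(\beta_j-\beta_k)}\Bigr|^2\,|d\mu| .
\]
Let $\Omega=\{\mu\in(i\R_{\ge0})^{n-1}:\|\mu-\nu\|\le1\}$, and let $\mathcal F$ be the family of Hecke--Maa{\ss} cusp forms $g$ with $\mu\in\Omega$. If $n$ is even, we require $g$ to have the parity of $f$; otherwise the period used here and in \cite{Bl} vanishes identically. For $g\in\mathcal F$ the conductor of $f\times\bar g$ is $\asymp D^2$, and \cite[Theorem 2]{Bl} gives
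\begin{equation}\label{blomer}
\sum_{g\in\mathcal F}|L(f\times\bar g,1/2+it)|^2\ll D^{1+\varepsilon}
\end{equation}
for $t=0$ and, as remarked there, for any fixed $t$.

For $n=2$, Humphries and Khan \cite{HK} obtained an asymptotic formula for the corresponding moment with harmonic weights. They use the Watson--Ichino formula, and point out that their method does not apply for $n\ge3$. In higher rank, asymptotic formulae are known when $f$ is fixed and $g$ runs through a large family ordered by conductor, with the continuous spectrum included; see Jana \cite{Ja} and Dobrowolski, Jana and Nunes \cite{DJN}. We treat the family $\mathcal F$ itself. Put
\[
S(f,s)=\sum_{g\in\mathcal F}\frac{|L(f\times\bar g,s)|^2}{L(\Ad g,1)},\qquad
P(\nu)=\Bigl(\frac n{4\pi}\Bigr)^{n-1}\int_\Omega d_{\rm spec}\mu\asymp D,
\]
\[
\M(f)=L(\Ad f,1)\log D+L'(\Ad f,1).
\]
We shall see that for large $D$
\begin{equation}\label{size}
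\M(f)\asymp L(f\times\bar f,1+1/\log D)\gg 1+L(\Ad f,1)\log D .
\end{equation}

\begin{theorem}
Fix $n\ge3$ and $s=1/2+it$, with $t\neq0$ if $n$ is even. Then $S(f,s)\ll D\M(f)$ for all $f$ with $D$ sufficiently large, and
\[
S(f,s)\sim\frac{2|\zeta(ns)|^2}{\zeta(n)}\,P(\nu)\,\M(f)\qquad\text{as }\M(f)\to\infty .
\]
For even $n$ one has $S(f,1/2)\ll D\M(f)(\log D)^2$.
\end{theorem}

The Ramanujan conjecture at finite places is not assumed, $\nu$ may lie on or near the walls of the Weyl chamber, and the radius $1$ can be replaced by any fixed positive number. Li's bounds \cite{Li} give $\M(f),L(\Ad g,1)\ll D^\varepsilon$, so the theorem contains \eqref{blomer}. By \eqref{size}, $\M(f)$ can remain bounded only along a sequence with $L(\Ad f,1)\ll1/\log D$. No such sequence is expected to exist. A short average over $t$ removes this proviso.

\begin{theorem}
Fix $n\ge3$ and a compact interval $J$ of positive length, with $0\notin J$ if $n$ is even. Then, as $D\to\infty$,
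\[
\int_JS(f,1/2+it)\,dt\sim\frac{2P(\nu)\M(f)}{\zeta(n)}\int_J|\zeta(n/2+int)|^2\,dt .
\]
\end{theorem}

We obtain no rate of convergence; for the connection between a power saving and subconvexity for $L(\Ad f,1/2)$ see \cite{HK}. Nor do we obtain an asymptotic formula at the central point when $n$ is even. There the Eisenstein series has an extra logarithm in the cusp of type $(n/2,n/2)$, and our estimate for the mass of $f$ in this cusp is too weak to absorb it.

As in \cite{Bl}, we start from the spectral expansion of $fE^*(\cdot,s)$, where $E^*$ is the maximal Eisenstein series. Let $h$ and $\tilde h$ be the heights of a lattice and of its dual. The bound \eqref{blomer} comes from $|E^*|^2\ll(h+\tilde h)^{1+\varepsilon}$. For $n\ge4$ there are other cusps, where several independent vectors are about equally short, in which $|E^*|^2$ is just as large as $h$. The Rankin--Selberg method bounds their contribution only by the size of the main term. The heart of the paper is Proposition 1, which shows that they are negligible. Its proof rests on a positive commutator for one piece of a Hecke operator (Lemma 4). The use of Hecke relations to control mass in the cusp goes back to Soundararajan \cite{So}, and the divergence of $\sum1/p$ enters much as in the Daboussi--K\'atai argument \cite{Ka}. To remove the continuous spectrum we use an observation of Lindenstrauss and Venkatesh \cite{LV}.

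\section{Automorphic forms and lattices}

Throughout, $n\ge3$ is fixed and $D$ is large. Let $X$ be the space of lattices $\Lambda\subset\R^n$ up to scaling. A Maa{\ss} form is a function on $X$ on which $O(n)$ acts by $1$ or $\det$, according to its parity. We write $\lambda_i$ for successive minima, and give quotient lattices the quotient metric. Let $X_1$ be the space of pairs $(\Lambda,\pm v)$ with $v\in\Lambda$ primitive. We scale these so that $|v|=1$, and put $H=\cov\Lambda$. All coverings of $X$ carry the lifted invariant measure. Thus the adjoint of summation over a Hecke correspondence is summation over the transposed correspondence.

For a primitive sublattice $M\subset\Lambda$, the shears $1+b$ with $b\in\Hom(\R^n/\R M,\R M)$ move $\Lambda$ in a compact torus. Its characters are $e(\operatorname{tr}b\xi)$ with $\xi\in\Hom(M,\Lambda/M)$. We call the resulting Fourier expansion the \emph{expansion along $M$}.

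The Whittaker expansion \cite[Section 5.3]{Go} of a function on $X_1$ is obtained by iteration. Put $x_1=v$ and $M_1=\Z v$. At step $i$ expand along $M_i$. The frequency $\xi_i$ vanishes on $M_{i-1}$, and we put $x_{i+1}=\xi_i(x_i)\in\Lambda/M_i$. If $x_{i+1}\neq0$, let $M_{i+1}$ be the primitive sublattice spanned by $M_i$ and $x_{i+1}$. Define $m_i$ and $y_i$ by letting $m_1\cdots m_i$ be the content of $x_{i+1}$ and $y_i=|x_{i+1}|/|x_i|$. Put
\[
N(m)=\prod m_i^{n-i},\qquad Y=\prod y_i^{n-i},\qquad d^*y=\prod y_i^{-i(n-i)}\frac{dy_i}{y_i}.
\]
Let $\mathcal H\subset L^2(X_1)$ consist of the functions with the $O(n)$-type of $f$ for which all terms with some $x_{i+1}=0$ vanish. With a suitable normalization of the measure, the Whittaker coefficients of $\psi\in\mathcal H$ satisfy
\begin{equation}\label{parseval}
\|\psi\|^2=\sum_{m\in\mathbb N^{n-1}}\int|\psi_m(y)|^2d^*y ,
\end{equation}
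and multiplication by $H$ becomes multiplication by $Y/N(m)$. We normalize $f$ by $f_m(y)=A(m)W_\nu(y)$ and $A(1,\dots,1)=1$, and likewise $g$. Here $W_\nu$ is the positive multiple of the completed Whittaker function for which $\int|W_\nu|^2Y\,d^*y=1$. Stade's formula \cite{St} evaluates $Z(\nu,\mu,s)=\int W_\nu\overline{W_\mu}\,Y^sd^*y$ for $\Re s>0$ as
\begin{equation}\label{stade}
Z(\nu,\mu,s)=\frac{\GR(n)}{\GR(ns)}\,
\frac{\prod_{j,k}\GR(s+\alpha_j-\beta_k)}{\prod_{j<k}|\GR(1+\alpha_j-\alpha_k)\GR(1+\beta_j-\beta_k)|}.
\end{equation}
In particular $Z(\nu,\nu,u)\asymp D^{u-1}$ for $u$ in a compact subset of $(0,\infty)$. The Whittaker--Plancherel theorem \cite[Chapter 15]{Wa} states that
\begin{equation}\label{planch}
\int|\psi|^2d^*y=\int_{(i\R_{\ge0})^{n-1}}|\langle\psi,W_\mu\rangle|^2d_{\rm Pl}\mu,\qquad
d_{\rm Pl}\mu=\frac{(n/4\pi)^{n-1}}{n\GR(n)}\,d_{\rm spec}\mu .
\end{equation}
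The constant is found by taking $\psi=W_\nu Y^u$ with $\nu$ regular and letting $u\to0$ in \eqref{stade}.

The Hecke operator $\psi\mapsto p^{-(n-1)/2}\sum_{[\Lambda':\Lambda]=p}\psi(\Lambda')$ has eigenvalue $a_p=A(1,\dots,1,p)$ on $f$. On $X_1$ it splits as $B_p+C_p$, where $C_p$ is the term $(\Lambda+\Z v/p,v/p)$. The usual computation of its effect on Fourier coefficients \cite[Section 9.3]{Go} gives
\begin{equation}\label{pieri}
(C_p\psi)_m=\psi_{(m_1/p,m_2,\dots)},\qquad
(B_p\psi)_m=\sum_{i=2}^n\psi_{(\dots,pm_{i-1},m_i/p,\dots)} .
\end{equation}
The entry $m_n/p$ is omitted, and non-integral indices contribute zero. Hence on $\mathcal H$ the operator $C_p$ is an isometry. The operators $\N_p=B_p^*B_p$ commute, preserve $N(m)$, and satisfy $0\le\N_p\le n^2\mathbf 1_{p\mid N(m)}$ on $\mathcal H$.

The Satake parameters $z_1,\dots,z_n$ of $f$ at $p$ have product $1$, and $|z_i|^{\pm1}\le p^\vartheta$ with $\vartheta=\frac12-\frac1{n^2+1}$ by \cite{LRS}. The coefficient $A(p^{k_1},\dots,p^{k_{n-1}})$ is a Schur polynomial in $z$. For $1\le j\le n-1$ we may shift the highest weight so that its $j$-th entry is zero. We then obtain a symmetric Laurent polynomial whose exponent vectors have $\ell^1$-norm at most $|k|_j=\sum_{i<j}ik_i+\sum_{i\ge j}(n-i)k_i$. In particular
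\begin{equation}\label{lrs}
A(p^{k_1},\dots,p^{k_{n-1}})\ll(1+|k|_j)^{n^2}p^{\vartheta|k|_j}.
\end{equation}

Let $\zeta^*(s)=\GR(s)\zeta(s)$ and $E^*(\Lambda,s)=\zeta^*(ns)\sum_{\pm v}H^s$. The residue at $s=1$ is $1/n$, and unfolding gives
\begin{equation}\label{unfold}
\begin{gathered}
\langle fE^*(\cdot,s),g\rangle=\GR(ns)L(f\times\bar g,s)Z(\nu,\mu,s),\\
\|g\|^2=n\GR(n)L(\Ad g,1).
\end{gathered}
\end{equation}
On $X$ put $h=\max_vH$ and $\kappa=\lambda_2/\lambda_1$. Let $\tilde h$ and $\tilde\kappa$ be the same quantities for the dual lattice. The next lemma refines \cite[Lemma 1]{Bl}, and like it rests on the expansion of Terras \cite{Te}.

\begin{lemma}
Locally uniformly for $\Re s=1/2$, $ns\notin\Z$, we have
\begin{equation}\label{E1}
E^*(\Lambda,s)=\zeta^*(ns)h^s+\zeta^*(n-ns)\tilde h^{1-s}+O\bigl((h/\kappa)^{1/2}+(\tilde h/\tilde\kappa)^{1/2}\bigr).
\end{equation}
For even $n$ we have $E^*(\Lambda,1/2)\ll(h+\tilde h)^{1/2}\log(2+h+\tilde h)$. The constant Laurent coefficient at $s=1$ is $\zeta^*(n)h+O(h/\kappa)$. Finally,
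\begin{equation}\label{count}
\#\{v:H\ge U\}\ll\bigl((h+\tilde h)/U\bigr)^{1/2}\qquad(U\ge1).
\end{equation}
\end{lemma}

\begin{proof}
Scale $\Lambda$ to covolume $1$. Take a Korkine--Zolotarev basis, with flag $\Lambda_1\subset\dots\subset\Lambda_n$ and Gram--Schmidt lengths $d_j\asymp\lambda_j$. Then $h=d_1^{-n}$ and $\tilde h\asymp d_n^n$, with equality if $\tilde\kappa\asymp d_n/d_{n-1}$ is large. In the sum over $\Lambda_j\setminus\Lambda_{j-1}$ apply Poisson summation along $\Lambda_{j-1}$. This gives
\[
E^*(\Lambda,s)=\sum_{j=1}^n\bigl(\zeta^*(ns+1-j)+T_j(s)\bigr)e_j,\qquad e_j=\frac{d_j^{\,j-1-ns}}{d_1\cdots d_{j-1}} .
\]
Here $T_1=0$. For $j\ge2$, $T_j$ is a series of $K$-Bessel functions with arguments $2\pi ad_j|\eta|$, where $a\ge1$ and $0\ne\eta\in\Lambda_{j-1}^*$. It is entire and $O(d_{j-1}/d_j)$ on compact sets.

We have $e_1=h^s$, $e_n=d_n^{n-ns}$ and $e_{j+1}/e_j=(d_{j+1}/d_j)^{j-ns}$. On $\Re s=1/2$ it follows that $e_j\ll h^{1/2}\kappa^{1-n/2}$ for $2\le j\le(n+1)/2$, and dually for $(n+1)/2\le j\le n-1$. This proves \eqref{E1}. The second claim follows from Cauchy's formula on a circle of radius $\asymp1/\log(2+h+\tilde h)$.

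At $s=1$ we have $e_j\ll h/\kappa$ for $j\ge2$. Only the term $j=n$ has a pole. It contributes $O(1+|\log d_n|)$ to the constant coefficient, which is admissible since $h/\kappa\gg h^{1/2}$.

For $\lambda_j\le r\ll\lambda_{j+1}$ there are $\ll r^j/(d_1\cdots d_j)\ll r^{n/2}(|e_j|+|e_{j+1}|)$ vectors of length at most $r$, where $e_j$ is taken at $s=1/2$. This gives \eqref{count}.
\end{proof}

Write $L(s)=L(f\times\bar f,s)$, $\sigma=1+1/\log D$ and $L_f=L(\sigma)$. The Dirichlet coefficients of $\log L(s)$ are non-negative. By \cite{Li} we have $L(1+\varepsilon)\ll D^\varepsilon$, and hence the convexity bound.

Let $\Xi(s)$ be $s(s-1)$ times the completion of $L(s)$. For $1<u\le2$,
\[
\sum_\rho\Re\frac1{u-\rho}=\frac{\Xi'}{\Xi}(u)=\frac1{u-1}+\log D+\frac{L'}{L}(u)+O(1).
\]
As in Stechkin's device, pair $\rho$ with $1-\bar\rho$. Each pair contributes $\gg(1+|\Im\rho|)^{-2}$, so the left side is $\gg\Xi'/\Xi(2)=\log D+O(1)$. Therefore, for some $c>0$,
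\begin{equation}\label{logder}
-\frac{L'}{L}(u)\le\frac1{u-1}+(1-c)\log D,\qquad L(\Ad f,1)\ll\frac{L_f}{\log D}.
\end{equation}
The second bound follows from the first by integration.

By \eqref{parseval}, $\|H^{\sigma/2}f\|^2\asymp L_f$. Applying this also to the dual form gives
\begin{equation}\label{apriori}
\int_X|f|^2(h^\sigma+\tilde h^\sigma)\ll L_f .
\end{equation}
Put $\phi=H^{\sigma/2}f/\|H^{\sigma/2}f\|\in\mathcal H$, and let $\omega$ be the probability measure on $X_1$ with density $|\phi|^2$. Under $\omega$, the function $H$ has the law of $Y/N(m)$, where $y$ and $m$ are independent with weights $|W_\nu|^2Y^\sigma d^*y$ and $|A(m)|^2N(m)^{-\sigma}$. By \eqref{stade}, $\log(Y/D)$ is tight, uniformly in $f$. By \eqref{lrs} with $j=1$, so is the $p$-part of $N(m)$, and $p\mid N(m)$ has probability $O(p^{2\vartheta-1})$.

\begin{lemma}
We have $\omega(1\le H\le D^2)\gg1$. If $D\to\infty$ and $\theta\to0$, then $\omega(D^{-\theta}\le H\le D^\theta)\to0$. For $U\ge1$,
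\begin{equation}\label{long}
\omega\bigl(1\le H\le(h+\tilde h)/U\bigr)\ll U^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The bound \eqref{long} follows from \eqref{count} and \eqref{apriori}.

Write $L(s)=\sum_kl(k)k^{-s}$, and let $k$ be a random integer with law $l(k)k^{-\sigma}/L_f$. It differs from $N(m)$ by a tight factor coming from $\zeta(ns)$. The variable $\log_Dk$ is compound Poisson, with bounded mean by \eqref{logder}. Any weak limit $\varrho$ of its laws is therefore an infinitely divisible probability measure on $[0,\infty)$. It suffices to show that $b=\min\operatorname{supp}\varrho$ is less than $1$ and that $\varrho(\{1\})=0$.

By \eqref{logder}, $\int e^{-wx}d\varrho(x)\ge e^{-(1-c)w}/(1+w)$ for all $w>0$. Hence $b\le1-c$. By convexity, $\sum l(k)e^{-k/x}=L(\Ad f,1)x+O(x^{1/2}D^{1/2+\varepsilon})$. So for $x\ge D^3$ the event $x\le k\le2x$ has probability $O(1/\log D)$, and $\varrho$ has no atom in $(3,\infty)$.

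An infinitely divisible law with an atom has finite L\'evy measure \cite[Theorem 27.4]{Sa}. If $\varrho(\{1\})>0$, then $\varrho$ is therefore a compound Poisson law shifted by $b$. Since $b\neq1$, its L\'evy measure has an atom $a>0$. Then all of $b+a,b+2a,\dots$ are atoms of $\varrho$, a contradiction.
\end{proof}

The next two sections are devoted to the following results.

\begin{prop}
If $D\to\infty$ and $\theta\to0$, then
\[
\omega\bigl(H\ge1,\ \lambda_1(\Lambda/v)\le D^\theta\bigr)\to0 .
\]
\end{prop}

\begin{prop}
If $L_f\to\infty$, then $\int_X|f|^2\min(h,\tilde h)=o(L_f)$.
\end{prop}

\section{Proof of Proposition 1}

The bounds coming from \eqref{pieri} hold only on $\mathcal H$, and cutting off a function takes it out of this space. We repair this by a local operator with cuspidal image, in the spirit of \cite{LV}. For a prime $\ell$ let $\mathcal D$ be the orthogonal projection of $L^2(X_1)$ onto the non-degenerate Whittaker terms with $\ell\nmid N(m)$. It commutes with $GL_n(\R)$, and with $B_p$ and $C_p$ for $p\ne\ell$.

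\begin{lemma}
The value $\mathcal D\psi(\Lambda,v)$ is a linear combination, with coefficients $O_\ell(1)$, of values $\psi(\Lambda',v)$ with $\ell^c\Lambda\subset\Lambda'\subset\ell^{-c}\Lambda$. Here $c$ depends only on $n$.
\end{lemma}

\begin{proof}
We show by descending induction on $i$ that $\mathcal D$ acts in this way on the partial Fourier coefficients indexed by $x_1,\dots,x_i$, through a formula that depends only on these vectors modulo a bounded power of $\ell$ and is zero if $\ell\mid x_i$. For $i=n$ this is the definition.

To pass from $i+1$ to $i$, sum the formula over $x_{i+1}$, one residue class modulo $\ell^c$ at a time. The indicator function of a class, as a function on $\ell^{-c}(\Lambda/M_i)$, is a linear combination of boundedly many characters $e(\varphi(x_{i+1}))$ with $\varphi\in\ell^{-c}(\Lambda/M_i)^*$. Multiplying the coefficients at $\Lambda'$ by this character and summing over all $x_{i+1}$ gives the previous coefficient at the lattice $(1+\varphi\otimes\tilde x_i)\Lambda'$, where $\tilde x_i\in M_i$ lifts $x_i$. If $\ell\nmid x_i$, lifts of $x_1,\dots,x_i$ form a basis of $M_i\otimes\Z_\ell$. The lattices obtained therefore depend only on these lifts modulo a bounded power of $\ell$.
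\end{proof}

Fix $2\le j\le n-1$. Let $\mathcal Y$ be the covering of $X_1$ consisting of the triples $(\Lambda,v,M)$, where $M\ni v$ is primitive of rank $j$. We say that an inclusion of index $p$ has type $1$, $2$ or $3$ according as it enlarges $\Lambda\cap\R v$, $M/v$ or $\Lambda/M$. On $L^2(\mathcal Y)$ write $B_p=V_p+V_p'$ for the parts of type $2$ and $3$. Let $r_p$ be the rank modulo $p$ of the frequency $\xi$ along $M$, viewed as an operator on $L^2(\mathcal Y)$.

\begin{lemma}
We have $V_p^*V_p-V_pV_p^*\ge(1-p^{1-r_p})/(p-1)$.
\end{lemma}

\begin{proof}
The operator $p^{n-1}V_p^*V_p$ sums over paths $\Lambda\supset\Lambda_-\subset\Lambda'$, and $p^{n-1}V_pV_p^*$ sums over paths $\Lambda\subset\Lambda_+\supset\Lambda'$, all steps being of type $2$. If $\Lambda'\ne\Lambda$, either path closes up to a square with $\Lambda_-=\Lambda\cap\Lambda'$ and $\Lambda_+=\Lambda+\Lambda'$. The two lower edges have a common type $a$, and the two upper edges a common type $b$. We have $b\le a$, because if $a\ne b$ then only one line in $\Lambda_+/\Lambda_-$ has the smaller type. The squares with $a=b=2$ cancel.

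The remaining paths of the first kind, including those with $\Lambda'=\Lambda$, end at $(1+\frac cp\varphi\otimes v)\Lambda$. Here $c$ runs modulo $p$, and $\varphi$ runs, up to scalars, through the linear forms on $\Lambda/p\Lambda$ that vanish on $v$ but not on $M$. Their sum multiplies the $x_2$-coefficient by
\[
p\,\#\{\varphi:\varphi(x_2)=0\}=\frac{p^{n-1}-p^{n-j}}{p-1}-p^{n-j}\mathbf 1_{x_2\in M+p\Lambda}+p^{n-1}\mathbf 1_{p\mid x_2}.
\]
The projections $\mathbf 1_{x_2\in M+p\Lambda}$ and $\mathbf 1_{\xi v\equiv0}$ coincide, since both average over the shears in $p^{-1}\Hom(\Lambda/M,\Z v)$.

The remaining paths of the second kind end at $(1+\frac1p\varphi\otimes x)\Lambda$. Here $x$ runs through the lines of $M/pM$ other than $v$, and $\varphi$ through all linear forms vanishing on $M$. Their sum multiplies the $\xi$-coefficient by $p^{n-j}\#\{x:\xi x\equiv0\}$. The kernel of $\xi$ modulo $p$ contains $(p^{j-r_p}-1)/(p-1)$ lines in all, and the lemma follows.
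\end{proof}

The lower bound is negative for $r_p=0$, so we construct an invariant subspace on which $r_p\ge1$. The Whittaker expansion can be carried out on $\mathcal Y$ as long as $M_i\subset M$, because the shears then preserve $\R M$. They also preserve $\cov M$ and $\Lambda/M$. Stop at the first $i$ for which $x_{i+1}$ is zero or lies outside $M/M_i$, and let $x$ be the image of $x_{i+1}$ in $\Lambda/M$. Let $\Pi_p'$ be the projection onto the terms with $p\nmid x$, let $\Pi_p''=\mathbf 1_{r_p\ge2}$, and put $\Pi_p=\Pi_p'\Pi_p''$. Since $x=\xi(x_i)$, we have $r_p\ge1$ on the range of $\Pi_p'$.

Hecke correspondences commute with real shears, so they preserve $x$ and $\xi$ as a real vector and a real linear map. As $V_p$ does not change $\Lambda/M$, it commutes with $\Pi_p'$. Lemma 4 now gives
\[
\|V_p\psi\|^2\ge\|V_p\Pi_p'\psi\|^2\ge p^{-1}\|\Pi_p^*\psi\|^2 .
\]
Hence $p^{-1/2}\Pi_p$ is $V_p^*$ times a contraction (Douglas' lemma \cite{Do}). It follows that the strong limit $R_p=p^{-1}\lim_{\epsilon\to0}V_p(V_p^*V_p+\epsilon)^{-1}\Pi_p$ exists and satisfies
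\begin{equation}\label{Rp}
V_p^*R_p=p^{-1}\Pi_p,\qquad\|R_p\|\le p^{-1/2},\qquad B_qR_p=R_pB_q\quad(q\neq p).
\end{equation}
Like $V_p$, it moves supports by multiplying $\cov M$ by $p$ and leaving $\Lambda/M$ unchanged.

Lemma 4 gives nothing for frequencies of rank one. These are treated separately.

\begin{lemma}
Let $2\le j\le n/2$. On the space of pairs $(\Lambda,M)$ put $H_M=\cov\Lambda/(\cov M)^{n/j}$, and let $f^{(1)}$ be the sum of the terms of rank one in the expansion of $f$ along $M$. There are $\epsilon,c>0$ such that $\int|f^{(1)}|^2H_M^{1+\epsilon}\ll D^{-c}$.
\end{lemma}

\begin{proof}
The kernel and image of a frequency of rank one determine primitive sublattices $M_{j-1}\subset M\subset M_{j+1}$. Continue expanding along $M_{j+1},M_{j+2},\dots$, and dually along $M_{j-1},M_{j-2},\dots$. All these shears preserve $H_M$, and all constant terms vanish because $f$ is cuspidal. By Parseval's identity the integral is a constant multiple of
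\begin{equation}\label{rank1}
\sum_m\frac{|A(m)|^2}{\prod m_i^{(1+\epsilon)c_i}}\cdot\int|W_\nu(y)|^2\prod y_i^{(1+\epsilon)c_i}d^*y,
\end{equation}
where $c_i=i(n-j)/j$ for $i\le j$ and $c_i=n-i$ for $i\ge j$.

Consider the Euler factor of the sum at $p$. Since $j\le n/2$, we have $\sum c_ik_i\ge|k|_j$. By \eqref{lrs}, all but boundedly many $k$ contribute $O(p^{-2})$ in total. Each remaining coefficient is a polynomial of weighted degree at most $|k|_j$ in the power sums $\sum z_i^{\pm a}$, and
\[
\Bigl|\sum_iz_i^{\pm a}\Bigr|^2p^{-a(1+\epsilon)}\le a\log L_p(1+\epsilon)\ll1 .
\]
So the Euler factor is $1+O(p^{-1-\epsilon}+\log L_p(1+\epsilon))$, and the sum is $\ll L(1+\epsilon)^{O(1)}\ll D^{O(\epsilon)}$.

Put $Y_r=\prod_{i\ge r}y_i^{n-i}$ and $T=1+|\alpha_1-\alpha_n|\ge D^{1/n^2}$. We claim that the integral in \eqref{rank1} can be restricted, with an error $O(1/D)$, to
\begin{equation}\label{support}
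Y_1\le D^{1+\epsilon},\qquad Y_r\le D^{1+\epsilon}/T\quad(r\ge2).
\end{equation}
By Kharchev and Lebedev \cite[Theorem 6.1]{KL}, the completed Whittaker function is $\prod y_i^{i(n-i)/2}$ times a factor of constant modulus times
\[
\int\prod_{k=1}^{n-1}\frac{\prod_{a\le k,\,b\le k+1}\Gamma(\frac12(\gamma_{k,a}-\gamma_{k+1,b}))}{\prod_{a\ne b}\Gamma(\frac12(\gamma_{k,a}-\gamma_{k,b}))}\,(\pi y_{n-k})^{-\sum_a\gamma_{k,a}}\,d\gamma .
\]
The top row $\gamma_n$ is $\alpha$, up to sign. The $k$-th row is integrated over $\Re\gamma_{k,a}=b_k+\dots+b_{n-1}$, where the $b_k>0$ are arbitrary.

Let $t$ and $t'$ be the imaginary parts of rows $k$ and $k+1$, in increasing order. Taking into account the normalization of $W_\nu$, Stirling's formula attaches to these rows the exponential factor $e^{-\pi\mathcal E/4}$, where
\[
\mathcal E=\sum_{a,b}|t_a-t_b'|-\sum_{a<b}|t_a-t_b|-\sum_{a<b}|t_a'-t_b'|=\int_\R\mathfrak d(x)(\mathfrak d(x)-1)\,dx
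\]
and $\mathfrak d(x)=\#\{t_b'\le x\}-\#\{t_a\le x\}$. Thus $\mathcal E\ge2\operatorname{dist}(t_a,[t'_a,t'_{a+1}])$ for every $a$, and the integrand decays exponentially away from interlacing rows. Write $\Delta(t)=\prod_{a<b}(1+|t_a-t_b|)$. For interlacing rows,
\[
\prod_{a,b}(1+|t_a-t_b'|)\le\Delta(t')^2,\qquad\Delta(t)\le\Delta(t')\prod_a(1+t'_{a+1}-t'_a)^{-1}.
\]
The top row has $\Delta=D$, so all lower rows have $\Delta\le D/T$. We conclude that
\[
W_\nu(y)\prod y_i^{-i(n-i)/2}\ll_bD^C(D/Y_1)^{b_{n-1}}\prod_{r\ge2}\bigl(D/(TY_r)\bigr)^{b_{n-r}},
\]
with $C$ independent of $b$. The right side may be multiplied by $\prod(1+y_i/D)^{-A}$ for any $A$. Indeed, differentiation along a simple root multiplies $W_\nu$ by $2\pi iy_i$, and $W_\nu$ is a Laplace eigenfunction with eigenvalue $O(T^2)$. Taking one $b_k$ large and the others small proves the claim.

Finally, $\prod y_i^{c_i}=\prod_{r\le j}Y_r^{w_r}$ with $w_r>0$, $\sum w_r=1$ and $w_1<1$. By \eqref{support} and \eqref{stade}, the integral is
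\[
\ll D^{O(\epsilon)}(D/T)^{1-w_1}Z(\nu,\nu,w_1)\ll D^{O(\epsilon)}T^{w_1-1}.\qedhere
\]
\end{proof}

We now prove Proposition 1. Suppose that it fails along some sequence.

\emph{Step 1: locating the mass.} Let $l_i=\log_D\lambda_i(\Lambda/v)$, so that $\sum l_i=\log_DH+o(1)$. If $l_1\le-a<0$, then $\lambda_1(\Lambda)\ll D^{-a/2}$. Hence \eqref{long} gives
\begin{equation}\label{neg}
\omega(H\ge1,\ l_1\le-a)\ll D^{-a/2}.
\end{equation}
Along a subsequence, the distribution of $(l_i)$ on $\{H\ge1\}$ converges to a measure on $0\le l_1\le\dots\le l_{n-1}$. This measure charges $\{l_1=0\}$, but by Lemma 2 not the origin. So for some $2\le j\le n-1$ and $0<\delta<1$ it gives mass $w>0$ to
\[
\{l_1=\dots=l_{j-1}=0,\ l_j\ge\delta\}
\]
and mass zero to $\{l_j=\delta\}$. On the former set $\log_D(\tilde h/H)$ has the limiting value $nl_{n-1}-2\sum l_i\ge(2j-n)l_{n-1}$. Therefore \eqref{long} forces $j\le n/2$.

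On $\mathcal Y$ define
\[
u=\log_D\lambda_1(M/v),\qquad k=\log_D\cov M,\qquad u'=\log_D\lambda_1(\Lambda/M).
\]
An inclusion of type $2$ or $3$ changes each of these by at most $\log_Dp$. Put $\tau=\delta/(100n)$ and $\mathcal R_a=\{u\ge-a,\ k\le a,\ u'\ge\delta-a\}$. On $\mathcal R_{3\tau}$ we have $H\ge1$, and $M/v$ is spanned by the vectors of $\Lambda/v$ of length at most $D^{\delta/2}$. So $\mathcal R_{3\tau}$ embeds into $X_1$. We regard functions supported in it as functions on either space. If $\theta\to0$ slowly enough, then $\B=\mathcal R_\theta$ satisfies $\omega(\B)\to w$, and so do $\mathcal R_{\theta/2}$ and $\mathcal R_{2\theta}$.

\emph{Step 2: cuspidal cutoffs.} For $\mathcal S\subset\mathcal R_\tau$, let $\chi_{\mathcal S}$ be the convolution of $\mathbf 1_{\mathcal S}$ with a fixed smooth, compactly supported, bi-$O(n)$-invariant probability density. Put $\phi_{\mathcal S}=\mathcal D(\chi_{\mathcal S}\phi)\in\mathcal H$. By Lemma 3, $\phi_{\mathcal S}=\mathbf 1_{\mathcal S}\mathcal D\phi$ outside a boundary layer of width $O_\ell(1/\log D)$ in $u,k,u'$.

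The Laplace equation and integration by parts give $\|\nabla\phi\|\ll D$, and hence $\|\nabla\phi_{\mathcal S}\|\ll D$. So the terms of $\phi_{\mathcal S}$ with some $y_i>D^2$ have norm $O(1/D)$, and so do those with $\|\xi\|>D^2$. Since $H\ge1$ on the support,
\begin{equation}\label{band}
\text{the part of $\phi_{\mathcal S}$ with $N(m)>D^{n^2}$ has norm $O(1/D)$.}
\end{equation}

Put $F=\phi_\B$, $\Phi=\phi_{\mathcal R_\tau}$ and $\eta=\|\phi-\mathcal D\phi\|\ll\ell^{\vartheta-1/2}$. Then $\|F\|\ge w^{1/2}-\eta-o(1)$. As $\mathcal D$ is an orthogonal projection, $\|F-\mathbf 1_\B\phi\|^2\le2\eta+o(1)$. Fix $\ell$ so large that $\|F-\mathbf 1_\B\phi\|\le w/10$ for large $D$. Since $\Phi=\mathcal D\phi$ on the support of $F=\mathcal DF$,
\[
\Re\langle\Phi,F\rangle=\Re\langle\phi,F\rangle\ge\tfrac9{10}w-o(1).
\]

From now on $p$ and $q$ run through the primes in $(D^{\epsilon_1},D^{\epsilon_2}]$, where $\epsilon_2=\tau/(24n)$ and $\epsilon_1>0$ is small and fixed. Put $\Sigma=\sum1/p=\log(\epsilon_2/\epsilon_1)+o(1)$.

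\emph{Step 3: a lower bound.} We claim that
\begin{equation}\label{lower}
\Re\sum_pp^{-1}\langle\Phi,\Pi_pF\rangle\ge w\Sigma/2 .
\end{equation}

Consider an orbit of the shears along $M_1,\dots,M_i$, with $M_i\subset M$, that meets the support of $F$ in $\mathcal Y$. The quotient $\Lambda/M$ is constant on it. So at every point of the orbit, all vectors of $\Lambda/v$ of length at most $D^{\delta/2}$ lie in $M/v$. Hence the two interpretations of $F$ agree on the whole orbit. As $F\in\mathcal H$, it has no terms with $x=0$. Apart from terms of norm $O(1/D)$ we have $|x|\le D^{2n}$, and then $x$ is divisible by $O(1/\epsilon_1)$ of our primes. Thus $\sum_p\|F-\Pi_p'F\|^2\ll1/\epsilon_1$.

Similarly, a frequency $\xi$ with $\|\xi\|\le D^2$ has entries $O(D^3)$ with respect to reduced bases. If its rank is at least $2$, then $r_p\ge2$ for all but $O(1/\epsilon_1)$ of our primes.

It remains to consider the terms of rank at most $1$. The set $\B$ is invariant under shears along $M$, and $f$ has no term of rank $0$. On $\B$ we have $H=H_MD^{o(1)}$, and each $(\Lambda,M)$ occurs with at most $D^{o(1)}$ vectors $v$. By Lemma 5, the terms of $\mathbf 1_\B\phi$ of rank at most $1$ have norm $o(1)$. Those of $F$ therefore have norm at most $w/10+o(1)$.

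Since $\sum p^{-2}=o(1)$, the Cauchy--Schwarz inequality gives $\sum_pp^{-1}\|F-\Pi_pF\|\le w\Sigma/10+o(1)$. This proves \eqref{lower}.

\emph{Step 4: the Hecke relation.} Put $b_p=a_pp^{-\sigma/2}$. By \eqref{logder}, $\sum_p|b_p|^2\ll1/\epsilon_1$. The eigenvalue equation for $f$ gives
\[
(B_p-b_p)\mathcal D\phi=-p^{-n\sigma/2}C_p\mathcal D\phi,
\]
and the right side has norm at most $p^{-3/2}$. The function $G_p=R_pF$ has norm at most $p^{-1/2}$. It is supported where $k=\log_Dp+o(1)$ and $u'\ge\delta-o(1)$. On the part of this set where $u\ge-\tau/2$ we have $(B_p-b_p)\Phi=(B_p-b_p)\mathcal D\phi$. On the rest, $(B_p-b_p)\Phi$ involves only values of $\phi$ with $l_1\le-\tau/3$. By \eqref{neg} its norm there is $\ll_\ell p^nD^{-\tau/12}\le p^{-n}$. Consequently $\langle(B_p-b_p)\Phi,G_p\rangle\ll_\ell p^{-2}$.

Divide $(\epsilon_1,\epsilon_2]$ into intervals $I$ of equal fixed length $\gamma\le\epsilon_1/10$. Write $p\in I$ if $\log_Dp\in I$, and put $s_I=\sum_{p\in I}1/p\ll\gamma/\epsilon_1$. Let $\Phi_I=\phi_{\mathcal S}$ for $\mathcal S=\mathcal R_\tau\cap\{\operatorname{dist}(k,I)\le\gamma\}$. These sets have bounded overlap, so $\sum_I\|\Phi_I\|^2\ll1$.

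The function $\Phi_I$ equals $\Phi$ near $k\in I$ and vanishes near $k=0$. Moreover $V_p'$ preserves $k$. For $p\in I$ it follows that $\langle V_p'\Phi,G_p\rangle=\langle B_p\Phi_I,G_p\rangle$. Together with \eqref{Rp} this gives
\begin{equation}\label{relation}
p^{-1}\langle\Phi,\Pi_pF\rangle=\langle V_p\Phi,G_p\rangle=b_p\langle\Phi_I,G_p\rangle-\langle B_p\Phi_I,G_p\rangle+O_\ell(p^{-2}).
\end{equation}
By Cauchy--Schwarz, the first terms on the right sum to $O(\gamma^{1/2}/\epsilon_1)$.

\emph{Step 5: an upper bound.} Let $I=(\epsilon,\epsilon+\gamma]$, $\N=\sum_{q\in I}\N_q$ and $\N^{(p)}=\N-\N_p$. On the terms with $N(m)\le D^{n^2}$ we have $0\le\N\le K$, where $K=n^4/\epsilon$. We damp the terms with many prime factors in $I$ by a polynomial of small degree. Put
\[
d=\lfloor\tau/(10\epsilon)\rfloor,\qquad Q(x)=(1-x/K)^d,\qquad\tilde Q(x)=(1-Q(x))/x .
\]
On $[0,K]$ we have $0\le Q(x)\le e^{-dx/K}$ and $0\le\tilde Q\le1$. For $p\in I$ write
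\[
B_p\Phi_I=Q(\N^{(p)})B_p\Phi_I+\sum_{q\in I,\ q\ne p}B_q^*B_q\tilde Q(\N^{(p)})B_p\Phi_I .
\]
By the choice of $d$, all functions occurring here are supported in $\mathcal R_{2\tau}$. The identity therefore holds on $\mathcal Y$ as well as in $\mathcal H$. The operators have norm $\ll D^\tau$ on $\mathcal H$. By \eqref{band}, we may thus assume $\N\le K$ when estimating norms, at a cost of $o(1)$.

Since $\N^{(p)}\ge\N-n^2$, we have
\[
\sum_{p\in I}\N_pQ(\N^{(p)})^2\ll\N e^{-2d\N/K}\ll K/d\ll1/\tau .
\]
So the first part contributes $\ll\tau^{-1/2}s_I^{1/2}\|\Phi_I\|+o(1)$ to $\sum_{p\in I}\langle B_p\Phi_I,G_p\rangle$. By \eqref{Rp}, the second part contributes
\[
\sum_{p\ne q}\langle B_q\tilde Q(\N^{(p)})B_p\Phi_I,R_pB_qF\rangle\ll K\|\Phi_I\|\,s_I^{1/2}\Bigl(\sum_{q\in I}\|B_qF\|^2\Bigr)^{1/2}+o(1).
\]
By \eqref{band}, the sum of $\|B_qF\|^2$ over all our primes is $O(1/\epsilon_1)$. Summing over $I$ and comparing \eqref{relation} with \eqref{lower}, we obtain
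\[
w\Sigma\ll\tau^{-1/2}\Sigma^{1/2}+\gamma^{1/2}\epsilon_1^{-2}+o(1),
\]
with an implied constant depending only on $n$. Choose first $\epsilon_1$ so small that $\Sigma$ is large in terms of $w$ and $\tau$, and then $\gamma\le\epsilon_1^4$. This is a contradiction, and Proposition 1 is proved.

\section{Proof of Proposition 2}

On $X_1$ put $H'=H^{-1}\lambda_1((\Lambda/v)^*)^{-n}\le\tilde h$. Where $\lambda_1(\Lambda/v)>1$, the vector $v$ is the unique shortest one up to sign, and $H'\asymp\tilde h$. By \eqref{apriori},
\begin{equation}\label{dual}
\int_{\lambda_1(\Lambda/v)>1}|\phi|^2(H'/H)^\sigma\ll1 .
\end{equation}
By Lemma 2 and Proposition 1, it suffices to show for each fixed $\epsilon>0$ that
\[
\B=\{\lambda_1(\Lambda/v)\ge D^\epsilon,\ H'\ge\epsilon H\}
\]
satisfies $\omega(\B)\to0$.

Let $\pi_A$ be the projection onto the terms with $m_1\le A$. Projections defined by $m_1$ commute with functions of $\Lambda/v$. By \eqref{lrs} with $j=2$, there is $c>0$ such that the terms with $p\mid m_1$ contribute $O(p^{-1-c})$ to the Euler factor of $\sum|A(m)|^2N(m)^{-\sigma}m_1^c$. So $m_1^c$ has bounded mean, and $\|\phi-\pi_A\phi\|\to0$ as $A\to\infty$, uniformly in $f$. It is therefore enough to prove $\|\mathbf 1_\B\pi_A\phi\|\to0$ for fixed $A$.

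Let $r=p^k$ with $A<p\le D^{\epsilon/(2n)}$ and $1\le k\le n$, and put $C_r=C_p^k$. This isometry maps the terms with $m_1=a$ onto those with $m_1=ar$. It maps functions on $\B$ to functions supported where $\lambda_1(\Lambda/v)>1$ and $H'\ge\epsilon r^{n-2}H$. The products $ar$ with $a\le A$ are distinct. Hence \eqref{dual} gives
\begin{equation}\label{sumr}
\sum_rr^{(n-2)\sigma}\|\mathbf 1_\B\pi_AC_r^*\phi\|^2\ll_\epsilon1 .
\end{equation}

Let $\mathrm h_k$ and $\mathrm e_k$ be the complete and elementary symmetric polynomials, with $z$ chosen so that $A(p^k,1,\dots,1)=\mathrm h_k(z)$. Insert the identity $z_1^k=\sum_i(-1)^i\mathrm h_{k-i}(z)\mathrm e_i(z_2,\dots,z_n)$ into Weyl's character formula and apply Pieri's rule. This gives
\[
A(p^km_1,m_2,\dots)=\mathrm h_k(z)A(m)+\sum_{i=1}^k(-1)^i\mathrm h_{k-i}(z)\sum_{m'}A(m').
\]
Here $N(m')=N(m)/p^i$, and the relation between $m$ and $m'$ has bounded multiplicity in both directions. Put $c_r=\mathrm h_k(z)r^{-\sigma/2}\ll1$. Then $r^{(n-2)\sigma/2}C_r^*\phi=c_r\phi+O(1/p)$ in $\mathcal H$, and \eqref{sumr} becomes
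\[
\|\mathbf 1_\B\pi_A\phi\|^2\sum_r|c_r|^2\ll_\epsilon1 .
\]

Since $|z_i|p^{-\sigma/2}\le2^{\vartheta-1/2}<1$, Newton's identities give
\[
\log L_p(\sigma)=\sum_{a\ge1}\frac{|\sum_iz_i^a|^2}{ap^{a\sigma}}\ll\sum_{k\le n}|c_{p^k}|^2 .
\]
The primes outside our range contribute $O_{A,\epsilon}(1)$ to $\log L_f$, by \eqref{logder}. So $L_f\to\infty$ implies $\sum_r|c_r|^2\to\infty$, and the proposition follows.

\section{Proofs of Theorems 1 and 2}

For a shortest vector $v$ we have $H=h\gg1$ and $\lambda_1(\Lambda/v)\asymp\kappa$. Lemma 2 and Proposition 1 therefore give
\begin{equation}\label{gap}
\int_{\kappa\le\log D}|f|^2h=o(L_f),\qquad\int_X|f|^2h\asymp L_f .
\end{equation}
Take $g=f$ in \eqref{unfold} and compare the constant Laurent coefficients at $s=1$. By Lemma 1 and \eqref{gap}, the left side gives $\zeta^*(n)\int|f|^2h+o(L_f)$. By \eqref{stade}, the right side gives $\GR(n)\M(f)+O(L(\Ad f,1))$. In view of \eqref{logder},
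\begin{equation}\label{height}
\int_X|f|^2h\sim\frac{\M(f)}{\zeta(n)}\asymp L_f .
\end{equation}
This proves \eqref{size}. The same statements hold for $\tilde h$ and $\tilde\kappa$, by duality.

Put $F=fE^*(\cdot,s)$. Lemma 1 and \eqref{apriori} give $\|F\|^2\ll L_f$, with an extra factor $(\log D)^2$ if $n$ is even and $t=0$. By \eqref{stade}, $|Z(\nu,\mu,s)|^2\asymp1/D$ on $\Omega$. The upper bounds of Theorem 1 now follow from \eqref{unfold} and Bessel's inequality.

Assume from now on that $ns\notin\Z$. By \eqref{E1} and \eqref{gap}, $\|F-F_1-F_2\|^2=o(L_f)$, where
\[
F_1=\zeta^*(ns)h^sf\,\mathbf 1_{\kappa>\log D},\qquad F_2=\zeta^*(n-ns)\tilde h^{1-s}f\,\mathbf 1_{\tilde\kappa>\log D}.
\]
By \eqref{height}, both $\|F_1\|^2$ and $\|F_2\|^2$ are asymptotic to
\[
\mathcal V=|\zeta^*(ns)|^2\M(f)/\zeta(n).
\]
We determine the spectral measure of $F$ jointly in the archimedean parameter $\beta$ and the Satake parameter $z$ at the prime $2$.

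It suffices to argue along subsequences. We may thus assume that $\alpha-\alpha^0$ converges, where $\alpha^0\in(i\R)^n$ has sum zero and a fixed stabilizer $W_0\subset S_n$, and the differences of distinct entries of $\alpha^0$ tend to infinity. We may also assume that each $2^{\alpha_j^0}$ converges. Near $\alpha$ we use the coordinate $r=\beta-\alpha^0$ modulo $W_0$. By Stirling's formula, $D|Z(\nu,\mu,s)|^2$ converges locally uniformly in imaginary $r$ to a positive continuous function. The density of $D^{-1}d_{\rm Pl}\mu$ also converges locally uniformly.

Let $\varphi$ be a $W_0$-invariant Paley--Wiener function and $\psi$ a symmetric polynomial. Let $\mathcal T$ be the operator with multiplier
\[
\psi(z)\sum_{w\in W_0\backslash S_n}\varphi(w\beta-\alpha^0).
\]
By the spherical Paley--Wiener theorem \cite[Chapter IV, Theorem 7.1]{He}, it is the product of a Hecke operator at $2$ and a convolution with uniformly bounded support. So it changes $h,\tilde h,\kappa,\tilde\kappa$ by bounded factors. The multiplier is uniformly bounded on the unitary dual, so $\|\mathcal T\|\ll1$ on both $L^2(X)$ and $L^2(X_1)$.

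Suppose that $\M(f)\to\infty$. By Proposition 2, for each fixed $A$ the function $F_1$ has squared norm $o(L_f)$ on $\{h\le A\tilde h\}$, and $F_2$ has squared norm $o(L_f)$ on $\{\tilde h\le h\}$. Hence
\begin{equation}\label{cross}
\langle\mathcal TF_1,F_2\rangle,\ \langle\mathcal TF_2,F_1\rangle=o(L_f).
\end{equation}

To compute $\langle\mathcal TF_1,F_1\rangle$, lift $F_1$ to $X_1$ by marking the shortest vector. This commutes with $\mathcal T$. By Proposition 1, the lift is within $o(L_f^{1/2})$ of $\zeta^*(ns)H^sf\,\mathbf 1_{H\ge1}$, whose Whittaker coefficients are
\[
\zeta^*(ns)A(m)N(m)^{-s}W_\nu(y)Y^s\,\mathbf 1_{N(m)\le Y}.
\]
Recall that $\log(Y/D)$ and the $2$-part of $N(m)$ are tight. By Lemma 2 we may therefore, with the same error, replace the condition $N(m)\le Y$ by the condition that the odd part of $N(m)$ be at most $D$.

The resulting vector is the tensor product of a function of $y$, a function of the $2$-part of $m$, and a function of the odd part of $m$. By \eqref{planch}, the first factor has spectral measure $|Z(\nu,\mu,s)|^2d_{\rm Pl}\mu$. On the second factor, the Hecke algebra acts by multiplication on the class functions on $SU(n)$, with the indices $m$ labelling the irreducible characters. By \eqref{lrs}, the normalized spectral measure of this factor has uniformly bounded density with respect to the Sato--Tate measure. The same reasoning applies to $F_2$, with the same archimedean measure, since $|Z|$ is invariant under $(\alpha,\beta,s)\mapsto(-\alpha,-\beta,1-s)$.

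Any vague limit of the spectral measures of $F/(2\mathcal V)^{1/2}$ is supported on the Hermitian parameters $(r,z)$ with bounded $\Re r$ and $z$. On this set the functions $\varphi(r)\psi(z)$ span a dense subspace of $C_0$, by the Stone--Weierstra{\ss} theorem. Along a subsequence we therefore have vague convergence to
\begin{equation}\label{limit}
\bigl(\lim|Z(\nu,\mu,s)|^2d_{\rm Pl}\mu\bigr)\otimes\mathfrak m,
\end{equation}
where $\mathfrak m$ is an absolutely continuous probability measure on the tempered parameters $z$.

We can now discard the unwanted spectrum. A non-tempered unitary $\beta$ has two entries with the same imaginary part. Such parameters lie in a closed null set for \eqref{limit}. By Langlands' theory, the non-cuspidal spectrum, including the residual spectrum, comes from cusp forms on proper Levi subgroups. These are unramified at all primes, so the central character of each block is a power of the idelic norm. As observed in \cite{LV}, this links the parameters at different places. We obtain
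\[
\prod_{i\in I}z_i=2^{\pm\sum_{i\in I'}\beta_i}
\]
for some non-empty proper subsets $I,I'\subset\{1,\dots,n\}$. In the coordinates $(r,z)$ these sets converge, locally uniformly, to a closed null set for \eqref{limit}.

Hence only the tempered cusp forms contribute in the limit. The boundary of the limiting window is also a null set. Integrating $\mathbf 1_\Omega\,(D|Z|^2)^{-1}$ against the spectral measure gives
\[
\sum_{g\in\mathcal F}\frac{|\langle F,g\rangle|^2}{\|g\|^2|Z(\nu,\mu,s)|^2}\sim2\mathcal V\int_\Omega d_{\rm Pl}\mu=\frac{2|\zeta^*(ns)|^2\M(f)}{\zeta(n)}\cdot\frac{P(\nu)}{n\GR(n)} .
\]
By \eqref{unfold} the left side equals $|\GR(ns)|^2S(f,s)/(n\GR(n))$. This proves Theorem 1.

The hypothesis $\M(f)\to\infty$ was used only in \eqref{cross}, and all other estimates are uniform for $t\in J$. For Theorem 2 we apply the same argument to the joint measure in $(t,r,z)$. It then suffices to prove \eqref{cross} after integration against a smooth function of $t\in J$.

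Split $F_1$ and $F_2$ into pieces $F_i^{a,b}$ according to $a=\lfloor\log h\rfloor$ and $b=\lfloor\log\tilde h\rfloor$. The product $\langle\mathcal TF_1^{a,b},F_2^{a',b'}\rangle$ vanishes unless $|a-a'|+|b-b'|\ll1$. It equals $e^{it(a+b')}$ times a function of $t$ which, together with its derivative, is $\ll\|F_1^{a,b}\|\|F_2^{a',b'}\|$. Since $h\gg\kappa$ and $\tilde h\gg\tilde\kappa$, only terms with $a+b'\gg\log\log D$ occur. One integration by parts and the Cauchy--Schwarz inequality bound the total by $O(L_f/\log\log D)$. The other cross term is treated in the same way, and Theorem 2 follows.

\end{document}
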